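\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*,itemsep=2pt}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathcal{K}}

\title{Spectra of diffusions with sub-Gaussian heat kernel bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
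\maketitle

\begin{abstract}
We determine which closed sets are spectra of symmetric diffusions with two-sided sub-Gaussian heat kernel bounds on unbounded doubling spaces. They are exactly the closed sets $E\subset[0,\infty)$ for which the logarithmic capacity of $E\cap[0,r]$ is comparable to $r$ for all $r>0$. We also bound the walk dimension from below in terms of the spectrum, and show that every larger value occurs when the set is uniformly perfect or self-similar.
\end{abstract}

\section{Introduction}\label{s.intro}

Two-sided heat kernel bounds describe a diffusion, up to constants, at every place and on every scale. They survive bounded perturbations of the energy \cite{GHL15} and, by a theorem of Chen \cite{Che24}, passage to pointed Gromov--Hausdorff limits. The spectrum of the generator is much more sensitive. It is a half-line for Euclidean space, while for the unbounded Sierpi\'nski gasket it is a null set with gaps on every scale \cite{Tep98}. Such gaps have been studied closely on finitely ramified fractals \cite{Str05,HSTZ12}, where the spectrum can be computed.

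It is known which volume growth exponents and walk dimensions can appear in these bounds. Barlow \cite{Bar04} found the answer for graphs and Murugan \cite{Mur25} for diffusions; a proof by Gromov--Hausdorff limits is given in \cite[Section 8]{Che24}. In this paper we solve the corresponding inverse problem for the spectrum.

We work in the following class. A metric measure space is a locally compact separable metric space with a Radon measure of full support. For Dirichlet forms we follow \cite{CF12}.

\begin{definition}\label{d.hke}
Let $\beta>1$. Let $(X,d,m)$ be an unbounded metric measure space such that $V(x,r):=m(B(x,r))$ is finite and $V(x,2r)\le CV(x,r)$ for all $x$ and $r$. Let $(\mathcal E,\mathcal F)$ be a strongly local regular symmetric Dirichlet form on $L^2(X,m)$. We call $(X,d,m,\mathcal E,\mathcal F)$ a \emph{sub-Gaussian space of walk dimension $\beta$} if its heat kernel exists and there are $c_1,\dots,c_4>0$ such that
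\begin{equation}\label{e.hke}
\frac{c_1\,e^{-c_2(d(x,y)^\beta/t)^{1/(\beta-1)}}}{V(x,t^{1/\beta})}\le p_t(x,y)\le
\frac{c_3\,e^{-c_4(d(x,y)^\beta/t)^{1/(\beta-1)}}}{V(x,t^{1/\beta})}
\end{equation}
for all $t>0$ and almost all $x,y$. Its \emph{spectrum} is the spectrum of the non-negative self-adjoint operator $\mathcal L$ associated with $(\mathcal E,\mathcal F)$.
\end{definition}

The Gaussian case $\beta=2$ is included. The unbounded Sierpi\'nski gasket \cite{BP88} and carpet \cite{BB92} are examples with $\beta>2$. The answer to the inverse problem is expressed through the logarithmic capacity $\capa$ and harmonic measure.

\begin{definition}\label{d.thick}
Let $E\subset[0,\infty)$ be closed. We call $E$ \emph{thick} if there is $c>0$ such that
\[
\capa(E\cap[0,r])\ge cr\qquad\text{for all }r>0.
\]
We call $E$ \emph{uniformly perfect} if there is $c>0$ with $\capa(E\cap[\lambda-r,\lambda+r])\ge cr$ for all $\lambda\in E$ and $r>0$, and \emph{self-similar} if $M_0E=E$ for some $M_0>1$.

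For $|z|<T$, let $\omega_E(z,T)$ be the probability that planar Brownian motion started at $z$ reaches the circle $\{|\cdot|=T\}$ before it hits $E$. With $\inf\emptyset=\infty$, put
\[
\beta(E):=\inf\Big\{\beta>0:\ \sup_{0<s<T}(T/s)^{1/\beta}\,\omega_E(-s,T)<\infty\Big\}.
\]
\end{definition}

\begin{theorem}\label{t.main}
A closed set $E\subset[0,\infty)$ is the spectrum of a sub-Gaussian space if and only if it is thick. More precisely:
\begin{enumerate}
\item\label{m.1} If a sub-Gaussian space of walk dimension $\beta$ has spectrum contained in $E$, then
\begin{equation}\label{e.nec}
\omega_E(-s,T)\le C(s/T)^{1/\beta}\qquad\text{for all }0<s<T.
\end{equation}
In particular $\beta\ge\beta(E)$, and $E$ is thick.
\item\label{m.2} If $E$ is thick, there is $\beta_0<\infty$ with the following property. For every $\beta>\beta_0$ there is a conservative sub-Gaussian space $(\R,|\cdot|,m,\mathcal E,\mathcal F)$ of walk dimension $\beta$ whose spectrum is exactly $E$. Its generator has an orthonormal basis of eigenfunctions.
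\item\label{m.3} If $E$ is moreover uniformly perfect or self-similar, one can take $\beta_0=\beta(E)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{r.main}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The map $z\mapsto\sqrt{-z}$ shows that $\beta([0,\infty))=2$. Hence $\beta(E)\ge2$ for every $E$, and part \ref{m.1} refines the familiar inequality $\beta\ge2$. Equality $\beta=\beta(E)$ holds for Euclidean space and for the Sierpi\'nski gasket (Example \ref{ex.sg}).
\item The spectrum of a sub-Gaussian space is never countable, but it can have Hausdorff dimension zero (Example \ref{ex.thin}).
\item Every sub-Gaussian space, for instance the unbounded Sierpi\'nski carpet, has the same spectrum as some sub-Gaussian diffusion on the line.
\item For doubling proper length spaces, \eqref{e.hke} follows from its upper bound and its near-diagonal lower bound \cite[Theorem 6.5]{GT12}. So part \ref{m.1} applies to all unbounded limit spaces in \cite[Theorem 1.2]{Che24} with scale function $r^\beta$.
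\end{enumerate}
\end{remark}

Here is the plan of the proof. Part \ref{m.1} comes from the subharmonicity of the logarithm of a matrix element of the resolvent. Most of the work is in the converse. We find a measure on $E$, which serves as a density of states, whose logarithmic potential is positive on $(0,\infty)$. A planar lattice turns this measure into a dense set of eigenvalues $\lambda_j\in E$ and assigns to each a position $x_j\in\R$, so that nearly equal eigenvalues are far apart. From finitely many pairs $(x_j,\lambda_j)$ we write down a spectral measure and take the corresponding finite string. The key estimate, Proposition \ref{p.chr}, shows that the kinetic and potential energies of the increasing solutions of this string are comparable at all places and scales. This forces the mass and the resistance to be doubling, uniformly in the approximation, and the diffusion is obtained in the limit.

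Spectra have been prescribed before without uniform control of the heat kernel: see \cite{CdV87} for finitely many eigenvalues of a manifold, \cite{HSS91} for essential spectra of Neumann Laplacians, and \cite{ST12} for connected fractals isospectral to fractal strings. Krein's theory \cite{KK74} gives a string with a prescribed spectral measure, but in general that string is far from doubling. Lower bounds on the capacity of spectra of one-dimensional operators belong to the Stahl--Totik theory; see \cite{Sim07} and, closest to \eqref{e.nec}, the theorem of Eichinger and Luki\'c \cite{EL20} for Schr\"odinger operators. Section \ref{s.nec} uses subharmonicity in the same spirit.

Three further ideas are borrowed. The potential of the density of states is read as a Lyapunov exponent, as in the Thouless formula \cite{Sim07}. Prescribing eigenvalues as a non-resonant function of position goes back to Craig \cite{Cra83} and P\"oschel \cite{Pos83}, who used KAM iteration at large coupling. Interpolating at a well-chosen subset of the nodes is a standard device for discrete orthogonal polynomials \cite{BKMM07}. Our contribution on the technical side is an estimate that needs no large coupling and is uniform over all scales.

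Section \ref{s.cap} relates thickness to harmonic measure, and Section \ref{s.nec} proves Theorem \ref{t.main}-\ref{m.1}. The density of states is constructed in Section \ref{s.dos} and the pairs $(x_j,\lambda_j)$ in Section \ref{s.pos}. Section \ref{s.string} contains the estimates on finite strings. In Section \ref{s.limit} we pass to the limit and finish the proof. Section \ref{s.ex} gives examples.

\begin{notation}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Throughout, $\rho:=1/\beta$.
\item $\D(z,r)$ is an open disc in $\mathbb C$, and $Z$ is planar Brownian motion. We write $\tau_E$ for its entrance time into $E$ and $\tau(T)$ for its exit time from $\D(0,T)$.
\item $C$ and $c$ are positive constants that may change from line to line. The relation $f\asymp g$ means $cg\le f\le Cg$. We write $\wedge$ for the minimum and $\vee$ for the maximum.
\end{enumerate}
\end{notation}

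\section{Capacity and harmonic measure}\label{s.cap}

This section collects three facts from classical potential theory; see \cite{Ran95} for background.

\begin{lemma}\label{l.cap}
Let $E\subset[0,\infty)$ be closed.
\begin{enumerate}
\item\label{c.1} $\omega_E(z,T)\le\omega_E(-|z|,T)$ whenever $|z|<T$.
\item\label{c.2} Suppose that $\capa(E\cap[\lambda-r,\lambda+r])\ge c_0r$ for all $r>0$. Then there are $C,\gamma_0>0$, depending only on $c_0$, such that
\[
\mathbb P_z\big(Z\text{ leaves }\D(\lambda,R)\text{ before }\tau_E\big)\le C(|z-\lambda|/R)^{\gamma_0}.
\]
\item\label{c.3} $E$ is thick if and only if $\beta(E)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{c.1} Let $K\subset E\cap[0,T)$ be compact. Off $K$, the probability of hitting $K$ before $\tau(T)$ is the Green potential in $\D(0,T)$ of a measure on $K$. For $s\in[0,T)$, the Green function
\[
\frac12\log\Big(1+\frac{(T^2-s^2)(T^2-|z|^2)}{T^2|z-s|^2}\Big)
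\]
does not increase when $z$ is replaced by $-|z|$. Now let $K$ increase to $E\cap[0,T)$.

\ref{c.2} For a non-polar compact set $K\subset\R$ with equilibrium measure $\mu_K$, let
\[
g_K(z):=\int\log|z-s|\dif\mu_K(s)-\log\capa K.
\]
This function is non-negative and harmonic off $K$, and it tends to zero at quasi-every point of $K$. Hence, if $\zeta$ is the exit time from a disc containing $z\notin K$,
\begin{equation}\label{e.green}
g_K(z)=\mathbb E_z[g_K(Z_\zeta);\ \zeta<\tau_K].
\end{equation}
Take $K=E\cap[\lambda-r,\lambda+r]$, the disc $\D(\lambda,5r)$, and $|z-\lambda|=2r$. Then
\[
\mathbb P_z(\zeta<\tau_K)\le\frac{\log(3r/\capa K)}{\log(4r/\capa K)}\le\frac{\log(3/c_0)}{\log(4/c_0)}<1.
\]
The claim follows by iteration, using the strong Markov property.

\ref{c.3} If $E$ is thick, apply \ref{c.2} with $\lambda=0$. If $\beta(E)<\infty$, choose $\epsilon\in(0,1)$ such that $\omega_E(-\epsilon T,T)\le\frac12$ for all $T$. Then $K:=E\cap[0,T]$ is non-polar, and \eqref{e.green} in $\D(0,T)$ gives
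\[
\log(\epsilon T/\capa K)\le\tfrac12\log(2T/\capa K).
\]
Thus $\capa K\ge\epsilon^2T/2$.
\end{proof}

\section{Lower bound on walk dimension}\label{s.nec}

\begin{proof}[Proof of Theorem \ref{t.main}-\ref{m.1}]
\emph{Step 1.} Fix $o\in X$ and points $y_n$ with $R_n:=d(o,y_n)\to\infty$. Let $f$ and $f_n$ be the indicators of $B(o,1)$ and $B(y_n,1)$, normalized in $L^2$. The function
\[
\Phi_n(z):=\langle(\mathcal L-z)^{-1}f,f_n\rangle
\]
is holomorphic off $E$, and $|\Phi_n(z)|\le1/\dist(z,E)$. By doubling and \eqref{e.hke}, for large $n$,
\[
R_n^{-C}(t\vee1)^{-C}e^{-C(R_n^\beta/t)^{1/(\beta-1)}}\le\langle e^{-t\mathcal L}f,f_n\rangle\le R_n^{C}(t\wedge1)^{-C}e^{-c(R_n^\beta/t)^{1/(\beta-1)}}.
\]
The quantity $st+(R_n^\beta/t)^{1/(\beta-1)}$ is at least $R_ns^\rho$ for all $t>0$. It is at most $3R_ns^\rho$ for $R_ns^{\rho-1}\le t\le2R_ns^{\rho-1}$. Integrating against $e^{-st}\dif t$ therefore gives
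\begin{equation}\label{e.decay}
-Cs^\rho-o(1)\le R_n^{-1}\log\Phi_n(-s)\le-cs^\rho+o(1)\qquad(n\to\infty),
\end{equation}
locally uniformly in $s>0$, where $c$ and $C$ do not depend on $s$.

\emph{Step 2.} Let $0<\epsilon<s<T$ and start $Z$ at $-s$. Stop it when it hits $[-2T,-T]$, leaves $\D(0,3T)$, or comes within distance $\epsilon$ of $E$. Let $\pi_\epsilon$ be the probability that it stops on $[-2T,-T]$. As $\log|\Phi_n|$ is subharmonic off $E$,
\[
\log\Phi_n(-s)\le\pi_\epsilon\max_{T\le s'\le2T}\log\Phi_n(-s')+\log^+(1/\epsilon).
\]
Divide by $R_n$ and use \eqref{e.decay} to get $\pi_\epsilon\le C(s/T)^\rho$. Letting $\epsilon\downarrow0$, we obtain
\begin{equation}\label{e.seg}
\mathbb P_{-s}\big(Z\text{ hits }[-2T,-T]\text{ before }\tau_E\wedge\tau(3T)\big)\le C(s/T)^\rho.
\end{equation}

\emph{Step 3.} Let $\pi$ be the probability that $\tau(T)<\tau_E$ and $|\operatorname{Im}Z_{\tau(T)}|\ge T/2$. From such an exit point, $Z$ hits $[-2T,-T]$ before $[0,\infty)$ and before time $\tau(3T)$ with probability at least an absolute positive constant. So \eqref{e.seg} gives $\pi\le C(s/T)^\rho$.

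The harmonic function $\operatorname{Re}z^2$ is non-negative on $E$. On the circle $|z|=T$ it is at least $-T^2$, and at least $T^2/2$ where $|\operatorname{Im}z|<T/2$. Optional stopping at $\tau_E\wedge\tau(T)$ yields
\[
s^2\ge\tfrac12T^2\big(\omega_E(-s,T)-\pi\big)-T^2\pi.
\]
Hence $\omega_E(-s,T)\le3\pi+2(s/T)^2$, which proves \eqref{e.nec}. By Lemma \ref{l.cap}-\ref{c.3}, $E$ is thick.
\end{proof}

\section{Density of states}\label{s.dos}

In this section we construct the measure that will govern the distribution of eigenvalues. For $\delta\in(0,\frac12]$, we split the logarithmic kernel into a regular and a singular part:
\[
\log|1-t|=g(t)-h(t),\qquad g(t):=\log(|1-t|\vee\delta),\qquad h(t):=\log^+\frac{\delta}{|1-t|}\qquad(t\ge0).
\]
Note that $\log|1-t|\le g(t)\le\log^+t$. For fixed $\lambda>0$, the function $s\mapsto h(\lambda/s)$ vanishes outside $(2\lambda/3,2\lambda)$, is non-decreasing for $s<\lambda$, and is non-increasing for $s>\lambda$. We fix
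\[
\eta:=1/500.
\]

\begin{proposition}\label{p.dos}
Let $E$ be thick. There is $\beta_0\in[\beta(E),\infty)$ such that for every $\beta>\beta_0$ there are $\delta\in(0,\frac12]$ and a measure $\nu$ on $E\setminus\{0\}$ satisfying, for all $\lambda>0$,
\begin{equation}\label{e.dos}
F(\lambda):=\nu((0,\lambda])\asymp\lambda^\rho,\qquad
\int g(\lambda/s)\dif\nu(s)\ge\lambda^\rho,\qquad
\int h(\lambda/s)\dif\nu(s)\le\eta\lambda^\rho.
\end{equation}
If $E$ is uniformly perfect or self-similar, one can take $\beta_0=\beta(E)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $\rho<\gamma<1/\beta(E)$. By Lemma \ref{l.cap}, $\omega_E(z,T)\le C_\gamma(|z|/T)^\gamma$. Let $\mathcal V$ be the family of subharmonic functions $v$ on $\mathbb C$ such that $v(\lambda)\le\lambda^\rho$ on $E$ and $\sup_z v(z)/(1+|z|^\rho)<\infty$. For $v\in\mathcal V$, stop $Z$ at $\tau_E\wedge\tau(T)$ and let $T\to\infty$. Since $\rho<\gamma$, this gives
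\[
v(z)\le\mathbb E_z|Z_{\tau_E}|^\rho\le|z|^\rho+\int_{|z|}^\infty\rho T^{\rho-1}\omega_E(z,T)\dif T\le A_\rho|z|^\rho,\qquad A_\rho:=1+\frac{C_\gamma\rho}{\gamma-\rho}.
\]
Let $U$ be the upper semicontinuous regularization of $\sup_{v\in\mathcal V}v$. It is subharmonic on $\mathbb C$, and harmonic off $E$ by Perron's argument. Since $|z|^\rho$ belongs to $\mathcal V$,
\[
|z|^\rho\le U(z)\le A_\rho|z|^\rho.
\]
The Riesz measure $\nu_0$ of $U$ is carried by $E\setminus\{0\}$, and $\nu_0((0,\lambda])\le C\lambda^\rho$ by Jensen's formula. As $\rho<1$ and $U(0)=0$, Hadamard's representation \cite[Chapter 4]{HK76} reads
\[
U(z)=\int\log|1-z/s|\dif\nu_0(s).
\]
For $\lambda,\epsilon>0$, Jensen's formula also gives
\begin{equation}\label{e.Q}
Q_\epsilon(\lambda):=\int\log^+\frac{\epsilon\lambda}{|s-\lambda|}\dif\nu_0(s)\le\sup_{|z-\lambda|=\epsilon\lambda}U(z)-\lambda^\rho.
\end{equation}
We will combine this with the inequality $h(\lambda/s)\le\log^+(2\delta\lambda/|s-\lambda|)$.

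\emph{Step 2.} Keep $\gamma$ fixed, and take $\nu=\nu_0$ and $\delta=\frac12$. Then $\int g(\lambda/s)\dif\nu\ge U(\lambda)\ge\lambda^\rho$, and
\[
\int h(\lambda/s)\dif\nu(s)\le Q_1(\lambda)\le(2^\rho A_\rho-1)\lambda^\rho.
\]
Since $2^\rho A_\rho\to1$ as $\rho\to0$, both integral bounds in \eqref{e.dos} hold for all large $\beta$.

\emph{Step 3.} Now let $E$ be uniformly perfect or self-similar, and let $\beta>\beta(E)$ be arbitrary. We claim that there is a closed set $E'\subset E$ such that
\begin{equation}\label{e.claim}
\int_{E'}\log|1-\lambda/s|\dif\nu_0(s)\ge\tfrac12\lambda^\rho\quad(\lambda>0),\qquad
\lim_{\epsilon\downarrow0}\ \sup_{\lambda\in E'\setminus\{0\}}\lambda^{-\rho}Q_\epsilon(\lambda)=0.
\end{equation}

If $E$ is uniformly perfect, take $E'=E$. Let $\lambda\in E$, $|z-\lambda|\le2\epsilon\lambda$ and $v\in\mathcal V$, with $\epsilon$ small. Stop $Z$ when it hits $E$ or leaves $\D(\lambda,\sqrt\epsilon\,\lambda)$. By Lemma \ref{l.cap}-\ref{c.2},
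\[
v(z)\le\big((1+\sqrt\epsilon)^\rho+C\epsilon^{\gamma_0/2}\big)\lambda^\rho,
\]
so the claim follows from \eqref{e.Q}.

If $M_0E=E$, then $\mathcal V$ is invariant under $v\mapsto M_0^{-\rho}v(M_0\,\cdot)$. Hence $U$, $\nu_0$ and $Q_\epsilon$ are all multiplied by $M_0^\rho$ under dilation by $M_0$. The function $Q_1$ is finite, so $Q_\epsilon\downarrow0$ pointwise. By Egorov's theorem, for each $\epsilon'>0$ the convergence is uniform on a compact set $K\subset E\cap[1,M_0)$ with $\nu_0([1,M_0)\setminus K)\le\epsilon'$. Put $E':=\{0\}\cup\bigcup_{n\in\mathbb Z}M_0^nK$. Then $\int_{E\setminus E'}\log^+(\lambda/s)\dif\nu_0\le C\epsilon'\lambda^\rho$, and \eqref{e.claim} holds if $\epsilon'$ is small.

In both cases let $\nu:=2\nu_0|_{E'}$ and $\delta\le\frac14$. The bound for $g$ follows from \eqref{e.claim}. Suppose that $\int h(\lambda/s)\dif\nu\ne0$, and let $\lambda'$ be a point of $E'$ nearest to $\lambda$. Then $\lambda/2\le\lambda'\le2\lambda$, and $|s-\lambda'|\le2|s-\lambda|$ for $s\in E'$. Hence $\int h(\lambda/s)\dif\nu\le2Q_{8\delta}(\lambda')$. For small $\delta$ this is at most $\eta\lambda^\rho$, uniformly in $\lambda$.

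\emph{Step 4.} In all cases $F(\lambda)\le C\lambda^\rho$. For $0<\epsilon<1$ we therefore have
\[
\lambda^\rho\le\int\log^+(\lambda/s)\dif\nu(s)=\int_0^\lambda F(s)\frac{\dif s}{s}\le C(\epsilon\lambda)^\rho+F(\lambda)\log(1/\epsilon).
\]
A small fixed $\epsilon$ gives $F(\lambda)\ge c\lambda^\rho$.
\end{proof}

From now until the end of Section \ref{s.limit}, we fix $E$, $\beta$, $\delta$ and $\nu$ as in Proposition \ref{p.dos}. Constants may depend on them.

\section{Eigenvalues and their positions}\label{s.pos}

We now discretize $\dif x\otimes\dif\nu$. Each pair $(x_j,\lambda_j)$ will give an eigenfunction with eigenvalue $\lambda_j$, concentrated within a distance of order $r_j:=\lambda_j^{-\rho}$ from $x_j$.

\begin{proposition}\label{p.pos}
There is a countable family $(x_j,\lambda_j)_{j\in J}$ in $\R\times(E\setminus\{0\})$, with the $\lambda_j$ distinct and dense in $E$, that has the following properties.
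\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} For every bounded interval $I$ and every $\lambda>0$,
\[
\big|\#\{j:x_j\in I,\ \lambda_j\le\lambda\}-|I|F(\lambda)\big|\le C(1+|I|\lambda^\rho)^{1/2}.
\]
\item\label{P2} For every $j\in J$ and $R>0$,
\[
\sum_{k\ne j,\ |x_k-x_j|\le R}h(\lambda_j/\lambda_k)\le\frac{R}{16\,r_j}.
\]
\item\label{P3} $r_j\le C|x_j|$ for every $j\in J$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1.} By the last bound in \eqref{e.dos}, $\nu$ has no atoms. Let $Y\subset E$ be its support in $[0,\infty)$; note that $0\in Y$. The map $\Lambda(u):=\min\{\lambda:F(\lambda)=u\}$, $u>0$, is strictly increasing, takes values in $Y$, and sends Lebesgue measure to $\nu$.

The function $u\mapsto h(\lambda/\Lambda(u))$ is non-decreasing to the left of $F(\lambda)$ and non-increasing to its right, and its integral is at most $\eta\lambda^\rho$. So if points $u_k>0$ are at distance at least $\epsilon$ from each other and from $F(\lambda)$, then
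\begin{equation}\label{e.unimodal}
\sum_kh(\lambda/\Lambda(u_k))\le\eta\lambda^\rho/\epsilon.
\end{equation}

Consider the lattice
\[
\Gamma:=\Big\{\Big(a+b\sqrt2,\ \frac{a-b\sqrt2}{2\sqrt2}\Big):a,b\in\mathbb Z\Big\}.
\]
It has covolume one, and $|xu|\ge\frac13$ for every non-zero $(x,u)\in\Gamma$. It is invariant under the area-preserving map $(x,u)\mapsto((3+2\sqrt2)x,(3-2\sqrt2)u)$. A power of this map sends a given axis-parallel rectangle $\mathcal R$ to one whose sides are comparable. Therefore
\begin{equation}\label{e.lattice}
\big|\#(\Gamma\cap\mathcal R)-|\mathcal R|\big|\le C(1+|\mathcal R|)^{1/2}.
\end{equation}

Let $(x_j,u_j)_{j\in J_0}$ be the points of $\Gamma$ with $u_j>0$, and put $\lambda_j:=\Lambda(u_j)$. The $u_j$ are distinct and dense in $(0,\infty)$, so the $\lambda_j$ are distinct and dense in $Y$. For this family, \ref{P1} follows from \eqref{e.lattice}, and \ref{P3} follows from $|x_j|F(\lambda_j)\ge\frac13$. The heights $u_k$ of the points with $|x_k-x_j|\le R$, including $u_j=F(\lambda_j)$, are $1/(6R)$-separated. By \eqref{e.unimodal}, the sum in \ref{P2} over $k\in J_0$ is at most $6\eta R\lambda_j^\rho$.

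\emph{Step 2.} To reach the rest of $E$, let $\mu_1,\mu_2,\dots$ be a sequence of distinct points, possibly finite or empty, that is dense in $E\setminus Y$. Put
\[
H_l:=\sup_{s\in Y\setminus\{0\}}\big(h(\mu_l/s)\vee h(s/\mu_l)\big)<\infty,\qquad b_l:=1+2^{l+1}\eta^{-1}H_l\mu_l^{-\rho}.
\]
Starting from $y_0=b_0=0$, we choose positions $y_l$ successively so that
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{ya} $y_l-y_{l-1}>l^2\mu_l^{-\rho}+b_l+b_{l-1}$;
\item\label{yb} $h(\mu_l/\mu_i)\vee h(\mu_i/\mu_l)\le2^{-l}\eta\,(y_l-y_i)(\mu_l\wedge\mu_i)^\rho$ for $1\le i<l$;
\item\label{yc} $|x-y_l|\,|u-F(\mu_l)|\ge\frac1{24}$ for all $(x,u)\in\Gamma$ with $|x-y_l|\le b_l$.
\end{enumerate}
Conditions \ref{ya} and \ref{yb} hold for all large $y_l$. By \eqref{e.lattice} applied to a coset of $\Gamma$, there are points $(y_l,v)\in\frac12\Gamma\setminus\Gamma$ with $y_l$ arbitrarily large and $|v-F(\mu_l)|\le1/(24b_l)$. They satisfy $|x-y_l|\,|u-v|\ge\frac1{12}$ for all $(x,u)\in\Gamma$, and hence \ref{yc}.

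Add the pairs $(y_l,\mu_l)$ to the family. Property \ref{P3} persists by \ref{ya}. Suppose that at least two new pairs lie in $I\times(0,\lambda]$, and let $l$ be the largest of their indices. Then $|I|\ge l^2\lambda^{-\rho}$ by \ref{ya}, so their number is at most $(|I|\lambda^\rho)^{1/2}$. Thus \ref{P1} persists too.

\emph{Step 3.} We verify \ref{P2}. Let $j\in J_0$ and $|y_l-x_j|\le R$. By \ref{ya}, there is at most one $l$ with $|y_l-x_j|\le b_l$. The $\nu$-measure of the interval between $\lambda_j$ and $\mu_l$ is $|u_j-F(\mu_l)|$. So for this $l$, monotonicity and \ref{yc} give
\[
h(\lambda_j/\mu_l)\le\frac{\eta\lambda_j^\rho}{|u_j-F(\mu_l)|}\le24\eta R\lambda_j^\rho.
\]
For any other $l$ with $h(\lambda_j/\mu_l)\ne0$, we have $b_l<R$ and $\mu_l<2\lambda_j$. Hence $h(\lambda_j/\mu_l)\le H_l\le2^{-l}\eta R\lambda_j^\rho$. The whole sum in \ref{P2} is thus at most $31\eta R\lambda_j^\rho$.

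Next consider the sum centred at a new pair $(y_l,\mu_l)$. If $R\le b_l$, the indices in $J_0$ contribute at most $24\eta R\mu_l^\rho$, by \ref{yc} and \eqref{e.unimodal}. If $R>b_l$, at most two of their heights are at distance less than $1/(6R)$ from $F(\mu_l)$, so they contribute at most $2H_l+6\eta R\mu_l^\rho\le7\eta R\mu_l^\rho$. By \ref{yb}, the other new pairs contribute at most $l2^{-l}\eta R\mu_l^\rho$. Since $31\eta<\frac1{16}$, this proves \ref{P2}.
\end{proof}

\section{Estimates on finite strings}\label{s.string}

Fix $M\ge2$ such that $F(\lambda)-F(\lambda/M)\ge c\lambda^\rho$ for all $\lambda>0$. For $a\in\mathbb Z$, the \emph{$a$-th band} is the set of $j\in J$ with $M^{a-1}<\lambda_j\le M^a$. Put $d_j(x):=|x-x_j|/r_j$. By \ref{P1},
\begin{equation}\label{e.band}
\sum_{j\text{ in the $a$-th band}}e^{-d_j(x)/8}\le C\qquad(a\in\mathbb Z,\ x\in\R).
\end{equation}
Let $L=M^b$ with $b$ a large integer, and put
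\[
J_L:=\{j\in J:|x_j|\le L,\ \lambda_j\le L\},\qquad N:=\#J_L<\infty.
\]
In the rest of this section, indices of the family range over $J_L$, and \emph{constants do not depend on $L$}.

We count the indices to the left of $x$ in a continuous way, by setting
\[
\theta_j(x):=1\wedge\frac{(x-x_j)^+}{r_j},\qquad\Theta(x):=\sum_j\theta_j(x),\qquad n(x):=\lceil\Theta(x)\rceil.
\]
Note that $\theta_j(x)=\one_{\{x_j<x\}}$ unless $d_j(x)<1$. With $g_-(t):=\log(1+t)$, define
\[
G(x,\lambda):=\sum_j\theta_j(x)g(\lambda/\lambda_j),\qquad G_-(x,\lambda):=\sum_j\theta_j(x)g_-(\lambda/\lambda_j).
\]
Both kernels $\kappa\in\{g,g_-\}$ are Lipschitz and vanish at $0$. If $\Delta(s)=\mu((0,s])$ for a finite signed measure $\mu$ that integrates $\log^+(1/s)$, then
\begin{equation}\label{e.parts}
\int\kappa(\lambda/s)\dif\mu(s)=\int_0^\infty\Delta(s)\,\frac\lambda s\,\kappa'\Big(\frac\lambda s\Big)\frac{\dif s}s,
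\qquad|t\kappa'(t)-\one_{\{t>1\}}|\le C(t\wedge t^{-1}).
\end{equation}

\begin{lemma}\label{l.growth}
Let $-L\le x\le y\le L$, $0<\lambda\le L$ and $D:=(y-x)\lambda^\rho$. Then
\begin{align*}
\tfrac12D-C&\le G(y,\lambda)-G(x,\lambda)\le C(1+D),\\
cD-C&\le G_-(y,\lambda)-G_-(x,\lambda)\le C(1+D).
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $R:=y-x>0$. Put
\[
\Delta(s):=\sum_{\lambda_j\le s}(\theta_j(y)-\theta_j(x))-RF(s\wedge L).
\]
We claim that $|\Delta(s)|\le C(Rs^\rho)^{1/2}$. It suffices to consider $s\le L$.

Suppose that $Rs^\rho\le1$. A non-zero term has $d_j(x)\le1$ and is at most $R\lambda_j^\rho$. By \eqref{e.band}, each band contains a bounded number of them, so $|\Delta(s)|\le CRs^\rho$.

Suppose that $Rs^\rho>1$, and compare the sum with $\#\{j:x_j\in[x,y),\ \lambda_j\le s\}$. The indices with $\lambda_j\le R^{-\beta}$ contribute $O(1)$ to both, by the previous case and \ref{P1}. Any other index contributes equally to both, unless $d_j(x)\wedge d_j(y)<1$. By \eqref{e.band}, there are at most $C(1+\log(Rs^\rho))$ such exceptions. The claim now follows from \ref{P1}.

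By \eqref{e.parts}, the increment associated with the kernel $\kappa$ equals
\[
R\int_{(0,L]}\kappa(\lambda/s)\dif\nu(s)+O(D^{1/2}).
\]
For $\kappa=g_-$, the integral is comparable to $\lambda^\rho$ because $F(s)\asymp s^\rho$. For $\kappa=g$, it is at most $C\lambda^\rho$. It is also at least $\lambda^\rho$, by \eqref{e.dos} and because $g(\lambda/s)\le0$ for $s>L$.
\end{proof}

Next we round the numbers $\theta_j(x)$ to $0$ or $1$. The obvious rounding makes a bounded error in each band, and we must prevent these errors from accumulating.

\begin{lemma}\label{l.round}
For $|x|\le L/2$ there is $S\subset J_L$ with $\#S=n(x)$ such that:
\begin{enumerate}
\item\label{r.1} $d_j(x)\le C$ for every $j$ in the symmetric difference of $S$ and $S_0:=\{j:x_j<x\}$;
\item\label{r.2} $\big|\sum_j(\one_S(j)-\theta_j(x))\kappa(\lambda/\lambda_j)\big|\le C$ for $\kappa\in\{g,g_-\}$ and $0<\lambda\le L$;
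\item\label{r.3} if $CL^{-\beta}\le s\le L$, there is $j\in S$ with $\lambda_j\asymp s$ and $d_j(x)\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e.band}, there is an integer $C_1$ such that each band contains at most $C_1$ indices with $d_j(x)<1$. By \ref{P1} and the choice of $M$, there is $C_2$ such that every interval of length $C_2M^{-a\rho}$ contains at least $5C_1+3$ points $x_j$ from the $a$-th band. Let $a_0$ be the least integer with $C_2M^{-a_0\rho}\le L/2$. Then $M^{a_0}\asymp L^{-\beta}$, and $a_0<b$ for large $L$.

We choose $S$ band by band in increasing order, keeping track of
\[
\Delta(s):=\sum_{\lambda_j\le s}(\one_S(j)-\theta_j(x)),\qquad e_a:=\Delta(M^a),\qquad I_a:=\int_0^{M^a}\Delta(s)\frac{\dif s}s.
\]
By \ref{P1} and \ref{P3}, only boundedly many $j\in J_L$ have $\lambda_j\le M^{a_0}$, and they satisfy $\lambda_j\asymp M^{a_0}$ and $d_j(x)\le C$. Put a suitable number of them in $S$, so that $0\le e_{a_0}<1$. Then $|I_{a_0}|\le C$.

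For $a_0<a\le b$, start from the part of $S_0$ in the $a$-th band. We modify it in one of two ways: we add indices of this band with $x_j\in[x,x+C_2M^{-a\rho}]$, or we delete indices with $x_j\in[x-C_2M^{-a\rho},x)$. Both intervals lie in $[-L,L]$. Before the modification $|e_a-e_{a-1}|\le C_1$, and each change alters $e_a$ by one. So with at most $5C_1+2$ changes we can arrange that
\[
e_a\in\begin{cases}
[-2C_1-1,-2C_1)&\text{if }a<b\text{ and }I_{a-1}\ge0,\\
[2C_1,2C_1+1)&\text{if }a<b\text{ and }I_{a-1}<0,\\
[0,1)&\text{if }a=b.
\end{cases}
\]
The last condition gives $\#S=n(x)$. Property \ref{r.1} holds by construction. Property \ref{r.3} holds because at least one index in the left interval is not deleted.

All changes in the $a$-th band have the same sign. Hence on $(M^{a-1},M^a]$ the function $\Delta$ stays within $2C_1$ of the segment joining $e_{a-1}$ and $e_a$. It follows that $\Delta$ and the increments $I_a-I_{a-1}$ are bounded. It also follows, for $a_0+2\le a<b$, that $I_a\le I_{a-1}$ if $I_{a-2},I_{a-1}\ge0$, and that $I_a\ge I_{a-1}$ if $I_{a-2},I_{a-1}<0$. Thus, along a run of values of the same sign, $|I_a|$ can grow only at the first step and at $a=b$. Consequently $|I_a|\le C$ for $a_0\le a\le b$.

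By \eqref{e.parts}, the sum in \ref{r.2} equals $\int_0^\lambda\Delta(s)\dif s/s+O(1)$, which is bounded.
\end{proof}

We now define the spectral measure of the string:
\begin{equation}\label{e.weights}
\sigma:=\sum_jw_j\delta_{\lambda_j},\qquad
w_j:=\lambda_j^{1/2}\exp\Big(-2G(x_j,\lambda_j)+2\sum_{x_k<x_j}h(\lambda_j/\lambda_k)\Big).
\end{equation}
The string is recovered from $\sigma$ by the classical procedure of Stieltjes, which we recall. Let $\varphi_0,\dots,\varphi_N$ be the orthogonal polynomials of $\sigma$, normalized by $\varphi_k(0)=1$, where $\varphi_N(z)=\prod_j(1-z/\lambda_j)$. For $0\le k<N$, put
\[
m_k:=\Big(\int\varphi_k^2\dif\sigma\Big)^{-1},\qquad\chi_k:=\sum_{i=0}^km_i\varphi_i,\qquad\chi_{-1}:=0.
\]
Then $\int\chi_kq\dif\sigma=q(0)$ for every polynomial $q$ of degree at most $k$. Both $\chi_k$ and $(\varphi_k-\varphi_{k+1})/z$ have degree $k$ and are orthogonal in $L^2(\lambda\dif\sigma)$ to all polynomials of lower degree. They are therefore proportional, and we obtain
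\begin{equation}\label{e.rec}
\chi_k-\chi_{k-1}=m_k\varphi_k,\qquad\varphi_{k+1}-\varphi_k=-z\ell_k\chi_k.
\end{equation}
Integrating the second identity against $\chi_k\dif\sigma$ gives $\ell_k=(\int\chi_k^2\lambda\dif\sigma)^{-1}>0$.

Give $\R^N$ the norm $(\sum_km_ku_k^2)^{1/2}$, and let $\mathcal L_L$ be the operator of the quadratic form
\[
\sum_{k=0}^{N-1}\frac{(u_{k+1}-u_k)^2}{\ell_k},\qquad u_N:=0.
\]
By \eqref{e.rec}, the vector $\psi_j:=(w_j^{1/2}\varphi_k(\lambda_j))_{k<N}$ is an eigenvector with eigenvalue $\lambda_j$. The $\psi_j$ form an orthonormal basis, since the square matrix $((m_kw_j)^{1/2}\varphi_k(\lambda_j))$ is orthogonal.

For real $z$, put
\[
\K_0(x,z):=\sum_{k<n(x)}m_k\varphi_k(z)^2,\qquad\K_1(x,z):=\sum_{k<n(x)}\ell_k\chi_k(z)^2.
\]
By orthonormality, for $p\in\{0,1\}$,
\begin{equation}\label{e.extremal}
\K_p(x,z)=\max\Big\{q(z)^2:\ \deg q<n(x),\ \int q^2\lambda^p\dif\sigma\le1\Big\}.
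\end{equation}

\begin{proposition}\label{p.chr}
Let $|x|\le L/2$.
\begin{enumerate}
\item\label{k.1} For $p\in\{0,1\}$ and $CL^{-\beta}\le s\le L$, we have $\K_p(x,-s)\asymp s^{-p-1/2}e^{2G_-(x,s)}$.
\item\label{k.2} For every $j\in J_L$, we have $\big|w_j\K_0(x,\lambda_j)-\one_{\{x_j<x\}}\big|\le Ce^{-d_j(x)/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $S$ from Lemma \ref{l.round}, write $d_j=d_j(x)$, and put
\[
\Pi_j:=\prod_{k\in S\setminus\{j\}}|1-\lambda_j/\lambda_k|,\qquad\alpha_j:=\lambda_j^{-1/4}w_j^{1/2}\Pi_j.
\]

\emph{Step 1.} By \eqref{e.weights} and Lemma \ref{l.round}-\ref{r.2},
\[
\log\alpha_j=G(x,\lambda_j)-G(x_j,\lambda_j)+\Big[\sum_{x_k<x_j}h(\lambda_j/\lambda_k)-\sum_{k\in S\setminus\{j\}}h(\lambda_j/\lambda_k)\Big]+O(1).
\]
Consider a non-zero term that does not cancel in the bracket. It has $r_k\asymp r_j$. By Lemma \ref{l.round}-\ref{r.1}, either $x_k$ lies between $x$ and $x_j$, or $d_k\le C$. In both cases $|x_k-x_j|\le(d_j+C)r_j$. So by \ref{P2} the bracket has absolute value at most $(d_j+C)/16$. Lemma \ref{l.growth} and Lemma \ref{l.round}-\ref{r.1} now give
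\begin{equation}\label{e.alpha}
\alpha_j\ge ce^{d_j/4}\quad(j\in S),\qquad
\alpha_j\le Ce^{-d_j/4}\quad(j\notin S),\qquad
|\log\alpha_j|\le C(1+d_j).
\end{equation}

\emph{Step 2.} For $j\in S$, let
\[
q_j(z):=\prod_{k\in S\setminus\{j\}}\frac{1-z/\lambda_k}{1-\lambda_j/\lambda_k}.
\]
Every polynomial $q$ of degree less than $n(x)=\#S$ equals $\sum_{j\in S}q(\lambda_j)q_j$. Hence the numbers $\hat q_j:=(\lambda_j^pw_j)^{1/2}q(\lambda_j)$ satisfy
\begin{equation}\label{e.graph}
\hat q_i=\sum_{j\in S}A_{ij}\hat q_j\quad(i\notin S),\qquad\text{where}\quad
|A_{ij}|=\frac{\alpha_i}{\alpha_j}\,\frac{(\lambda_i/\lambda_j)^{p/2+1/4}}{|1-\lambda_i/\lambda_j|}.
\end{equation}
We have $|1-t|^{-1}\le Ce^{h(t)}/(1+t)$. If $h(\lambda_i/\lambda_j)\ne0$, then $r_j\le2r_i$, and \ref{P2} gives
\[
h(\lambda_i/\lambda_j)\le\frac{|x_i-x_j|}{16\,r_i}\le\frac{d_i+d_j}8.
\]
Together with \eqref{e.alpha}, this shows for both $p=0$ and $p=1$ that
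\begin{equation}\label{e.matrix}
|A_{ij}|\le C\Big(\frac{\lambda_i}{\lambda_j}\wedge\frac{\lambda_j}{\lambda_i}\Big)^{1/4}e^{-(d_i+d_j)/8}.
\end{equation}
By \eqref{e.band}, the row and column sums of $(|A_{ij}|)$ are bounded. By Schur's test, so is the operator norm of $A$. Therefore
\begin{equation}\label{e.sampling}
\int q^2\lambda^p\dif\sigma\asymp\sum_{j\in S}\lambda_j^pw_jq(\lambda_j)^2\qquad\text{whenever }\deg q<n(x).
\end{equation}

\emph{Step 3.} The values $q(\lambda_j)$, $j\in S$, can be chosen freely. So \eqref{e.extremal} and \eqref{e.sampling} give
\[
\K_p(x,-s)\asymp\sum_{j\in S}\frac{q_j(-s)^2}{\lambda_j^pw_j}
=\prod_{k\in S}\Big(1+\frac s{\lambda_k}\Big)^2\ \sum_{j\in S}\frac{\lambda_j^{3/2-p}}{(\lambda_j+s)^2\,\alpha_j^2}.
\]
The product is comparable to $e^{2G_-(x,s)}$ by Lemma \ref{l.round}-\ref{r.2}. By \eqref{e.alpha} and \eqref{e.band}, the last sum is at most
\[
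C\sum_{a\in\mathbb Z}\frac{M^{a(3/2-p)}}{(M^a+s)^2}\le Cs^{-p-1/2}.
\]
The index given by Lemma \ref{l.round}-\ref{r.3} contributes at least $cs^{-p-1/2}$. This proves \ref{k.1}.

For \ref{k.2}, take $p=0$. Since $\psi_j$ is a unit vector, $0\le w_j\K_0(x,\lambda_j)\le1$. If $j\in S$, use a multiple of $q_j$ in \eqref{e.extremal}. By \eqref{e.matrix},
\[
w_j\K_0(x,\lambda_j)\ge\Big(1+\sum_{i\notin S}A_{ij}^2\Big)^{-1}\ge1-Ce^{-d_j/4}.
\]
If $j\notin S$, then \eqref{e.graph} and the Cauchy--Schwarz inequality give
\[
w_j\K_0(x,\lambda_j)\le\sum_{k\in S}A_{jk}^2\le Ce^{-d_j/4}.
\]
By Lemma \ref{l.round}-\ref{r.1}, we may replace $S$ by $S_0$ in these two estimates after enlarging $C$.
\end{proof}

\section{Dirichlet form on the limit string}\label{s.limit}

We place the finite string on the line. For $0\le k<N$, let $\xi_k:=\max\{x:\Theta(x)\le k\}$. Then $n(\xi_k)=k$, and $k<n(x)$ if and only if $\xi_k<x$. Define the mass and resistance measures
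\[
m^L:=\sum_km_k\delta_{\xi_k},\qquad\ell^L:=\sum_k\ell_k\delta_{\xi_k}.
\]

\begin{lemma}\label{l.doubling}
Let $I=[x,x+R)$ and $I'=[x+R,x+2R)$ lie in $[-L/2,L/2]$, with $CL^{-\rho}\le R\le cL$. Then, uniformly in $L$,
\begin{equation}\label{e.doubling}
m^L(I)\asymp m^L(I'),\qquad\ell^L(I)\asymp\ell^L(I'),\qquad m^L(I)\,\ell^L(I)\asymp R^\beta.
\end{equation}
\end{lemma}

\begin{proof}
Put $s:=(C_*/R)^\beta$, and evaluate all polynomials at $z=-s$. By Lemma \ref{l.growth} and Proposition \ref{p.chr}-\ref{k.1}, we can fix $C_*$ so large that $\K_0$ and $\K_1$ grow by a factor between $2$ and $C$ across each of $I$ and $I'$. The restrictions on $R$ put $s$ in the range of that proposition. Summing \eqref{e.rec} by parts gives
\[
\varphi_{n(y)}\chi_{n(y)-1}=\K_0(y,-s)+s\K_1(y,-s),
\]
and the two terms on the right are comparable by Proposition \ref{p.chr}-\ref{k.1}.

By \eqref{e.rec}, the sequences $\varphi_k$ and $\chi_k$ are positive and increasing in $k$. Their product grows by a bounded factor across $I\cup I'$. Hence they remain comparable there to $\varphi:=\varphi_{n(x)}$ and $\chi:=\chi_{n(x)-1}$, respectively. Taking the increments of $\K_0$ and $\K_1$ across $I$, we get
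\[
m^L(I)\,\varphi^2\asymp\varphi\chi,\qquad s\,\ell^L(I)\,\chi^2\asymp\varphi\chi.
\]
The same estimates hold for $I'$, and \eqref{e.doubling} follows.
\end{proof}

Multiplying $m^L$ by a constant and dividing $\ell^L$ by the same constant changes neither $\mathcal L_L$ nor \eqref{e.doubling}. We use this freedom to arrange $m^L([0,1))=1$, and we renormalize the $\psi_j$ accordingly. By \eqref{e.doubling}, the measures $m^L$ and $\ell^L$ are then uniformly bounded on each compact set. Along a subsequence, which we fix, they converge vaguely to Radon measures $m$ and $\ell$.

The limits satisfy \eqref{e.doubling} whenever the endpoints are not atoms. In particular, the mass of a point is at most a constant times the mass of an arbitrarily small punctured neighbourhood of it, so there are no atoms. Thus $m$ and $\ell$ satisfy \eqref{e.doubling} for all $x\in\R$ and $R>0$. They are doubling, have full support, and give infinite mass to each half-line.

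Let $\mathcal F$ consist of the continuous $u\in L^2(\R,m)$ with $\dif u=u'\dif\ell$ for some $u'\in L^2(\R,\ell)$, and put
\[
\mathcal E(u,u):=\int_\R(u')^2\dif\ell.
\]
This is the Dirichlet form of the diffusion with speed measure $m$ and scale measure $\ell$. Since $\ell$ is infinite on both half-lines, it is regular, strongly local and recurrent, hence conservative \cite[Section 2.2.3]{CF12}. Let $\mathcal L$ be the associated operator.

\begin{proposition}\label{p.hke}
$(\R,|\cdot|,m,\mathcal E,\mathcal F)$ is a sub-Gaussian space of walk dimension $\beta$.
\end{proposition}

\begin{proof}
We use the following result of Grigor'yan and Telcs \cite[Theorems 5.15 and 6.5]{GT12}. Consider a strongly local regular Dirichlet form on an unbounded proper geodesic space with a doubling measure. If the elliptic Harnack inequality holds, and the mean exit time from $B(x,r)$ starting at $x$ is comparable to $r^\beta$ for all $x$ and $r$, then \eqref{e.hke} holds.

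Here harmonic functions on an interval are affine functions of the scale. So the Harnack inequality follows from the doubling of $\ell$. The mean exit time from $I=(x-r,x+r)$ starting at $x$ is
\[
\int_I\frac{\ell((x-r,x\wedge y))\,\ell((x\vee y,x+r))}{\ell(I)}\dif m(y).
\]
By \eqref{e.doubling}, this is comparable to $\ell(I)m(I)$, and hence to $r^\beta$.
\end{proof}

It remains to identify the spectrum. We regard a vector $u\in\R^N$ as the step function $x\mapsto u_{n(x)}$, which takes the value $u_k$ at $\xi_k$.

\begin{lemma}\label{l.compact}
Let $\lambda\in\R$ and $f\in C_c(\R)$. Suppose that $(\mathcal L_L-\lambda)u^L=f$ in $L^2(m^L)$, and that the norms $\|u^L\|_{L^2(m^L)}$ are bounded. Then every subsequence of $(u^L)$ has a further subsequence that converges locally uniformly to some $u$ in the domain of $\mathcal L$ with $(\mathcal L-\lambda)u=f$.
\end{lemma}

\begin{proof}
Put $v_k:=(u^L_{k+1}-u^L_k)/\ell_k$, $v_{-1}:=0$ and $v^L(x):=v_{n(x)-1}$. For $x<y$,
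\begin{align*}
u^L(y)-u^L(x)&=\int_{[x,y)}v^L(t+)\dif\ell^L(t),\\
v^L(y)-v^L(x)&=-\int_{[x,y)}(\lambda u^L+f)\dif m^L.
\end{align*}
The energies $\sum_k\ell_kv_k^2=\int(\lambda u^L+f)u^L\dif m^L$ are bounded. So the two increments are at most $C\ell^L([x,y))^{1/2}$ and $Cm^L([x,y))^{1/2}$ in absolute value. As $m$ and $\ell$ have no atoms, $u^L$ and $v^L$ are asymptotically equicontinuous on compact sets. The $L^2$ bounds show that they are also locally bounded.

By the Arzel\`a--Ascoli theorem in the form \cite[Lemma 5.1]{Che24}, a subsequence converges locally uniformly to continuous functions $u\in L^2(m)$ and $v\in L^2(\ell)$. They satisfy $\dif u=v\dif\ell$ and $\dif v=-(\lambda u+f)\dif m$. Hence $u\in\mathcal F$, and integration by parts gives $\mathcal E(u,\phi)=\int(\lambda u+f)\phi\dif m$ for all $\phi\in\mathcal F\cap C_c(\R)$. By regularity, this extends to all $\phi\in\mathcal F$.
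\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}-\ref{m.2} and \ref{m.3}]
By Propositions \ref{p.dos} and \ref{p.hke}, it suffices to show that $\spec\mathcal L=E$ and that the spectrum is pure point.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $f\in C_c(\R)$, let $\sigma_f^L$ and $\sigma_f$ be its spectral measures for $\mathcal L_L$ and $\mathcal L$. For $s>0$, Lemma \ref{l.compact} shows that $(\mathcal L_L+s)^{-1}f\to(\mathcal L+s)^{-1}f$ locally uniformly. So the Stieltjes transforms converge, and $\sigma_f^L\to\sigma_f$ vaguely. Each $\sigma_f^L$ is carried by the closed set $E$, and therefore so is $\sigma_f$. Thus $\spec\mathcal L\subset E$.

\item Fix $j\in J$, so that $j\in J_L$ for large $L$. We have
\[
\int_{(-\infty,x)}\psi_j^2\dif m^L=w_j\K_0(x,\lambda_j).
\]
By Proposition \ref{p.chr}-\ref{k.2}, the integral of $\psi_j^2$ over a fixed interval $[x_j-Cr_j,x_j+Cr_j]$ is at least $\frac12$ for all large $L$. Lemma \ref{l.compact}, with $f=0$, then gives a non-zero eigenfunction of $\mathcal L$ with eigenvalue $\lambda_j$. Since the $\lambda_j$ are dense in $E$, we obtain $\spec\mathcal L=E$.

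\item Let $f\in C_c(\R)$ be supported in $(-R,R)$. By Proposition \ref{p.chr}-\ref{k.2} at $x=\pm R$,
\[
\sigma_f^L(\{\lambda_j\})\le C_f\,e^{-(|x_j|-R)/(4r_j)}\qquad\text{if }|x_j|>R.
\]
Let $0<s<T$. By \ref{P1}, the right side is summable over those $j\in J$ with $\lambda_j\in(s,T)$. So for each $\epsilon>0$ there is a finite set $P$ such that $\sigma_f^L((s,T)\setminus P)\le\epsilon$ for all large $L$. The set $(s,T)\setminus P$ is open, so $\sigma_f$ obeys the same bound. Hence $\sigma_f$ is purely atomic. As $C_c(\R)$ is dense in $L^2(m)$, the eigenfunctions are complete.\qedhere
\end{enumerate}
\end{proof}

\section{Some examples}\label{s.ex}

\begin{example}\label{ex.thin}
Let $K\subset[1,2]$ be compact and let $E:=\{0\}\cup\bigcup_{n\in\mathbb Z}2^nK$. If $K$ is polar, then so is $E$. Otherwise $E$ is thick, by scaling. Thus $E$ is the spectrum of a sub-Gaussian space if and only if $\capa K>0$. In that case every walk dimension above $\beta(E)$ occurs, and none below it does. There are Cantor sets of positive capacity and Hausdorff dimension zero, for instance those with $2^n$ intervals of length $e^{-n^2}$ at stage $n$ \cite[Section 5.3]{Ran95}. They give spectra of Hausdorff dimension zero.
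\end{example}

\begin{example}\label{ex.sg}
Let $E$ be the spectrum of the unbounded Sierpi\'nski gasket, whose walk dimension is $\beta_{\mathrm{SG}}=\log5/\log2$ \cite{BP88}. Let $\mathcal J\subset[0,5]$ be the Julia set of $w\mapsto w(5-w)$. Let $\phi$ be the entire function with
\[
\phi(5z)=\phi(z)(5-\phi(z)),\qquad\phi(0)=0,\qquad\phi'(0)=1.
\]
After a normalization of the generator, $E$ is the union of $\phi^{-1}(\mathcal J)$ and a countable set \cite{Tep98}.

Let $g_{\mathcal J}$ be the Green function of $\mathcal J$, as in Section \ref{s.cap}. The function $W:=g_{\mathcal J}\circ\phi$ is continuous, vanishes on $\phi^{-1}(\mathcal J)$, is positive and harmonic elsewhere, and satisfies $W(5z)=2W(z)$. Countable sets are polar, so optional stopping gives
\[
\omega_E(-s,T)\ge\frac{W(-s)}{\max_{|z|=T}W(z)}\ge c\,(s/T)^{\log2/\log5}.
\]
Hence $\beta(E)\ge\beta_{\mathrm{SG}}$, and Theorem \ref{t.main}-\ref{m.1} gives equality. So Brownian motion on the gasket has the smallest walk dimension that its spectrum allows. Since $5E=E$, Theorem \ref{t.main}-\ref{m.3} shows that the walk dimensions of the sub-Gaussian spaces with this spectrum form exactly the half-line $[\beta_{\mathrm{SG}},\infty)$.
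\end{example}

\begin{remark}
We end with three questions that Theorem \ref{t.main} leaves open.
\begin{enumerate}
\item We do not know when the endpoint $\beta=\beta(E)$ is attained. In particular, \eqref{e.nec} is only shown to be necessary in the Gaussian case. The construction needs the strict positivity in the second bound of \eqref{e.dos}.
\item For a general thick set, we have not shown that $\beta_0=\beta(E)$. The extra hypothesis in Theorem \ref{t.main}-\ref{m.3} is used only in Step 3 of Proposition \ref{p.dos}.
\item Our measure $m$ is doubling, but the volume of a ball depends on its centre. For spaces with uniform volume growth, as in \cite{Che24,Mur25}, thickness is necessary by Theorem \ref{t.main}-\ref{m.1}. We do not know whether it is sufficient in that smaller class.
\end{enumerate}
\end{remark}

\end{document}
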